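\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newenvironment{proof}{\begin{trivlist}\item[]{\sc Proof. }}{\hfill$\blacksquare$\end{trivlist}}
\newcommand{\R}{\mathbb R}
\newcommand{\Id}{\mathrm I}
\newcommand{\D}{\mathsf D}
\newcommand{\m}{\mathsf m}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Cc}{\mathcal C}
\newcommand{\hs}[1]{\|#1\|_{\tau}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{On the geometrical optics limit for electromagnetic scattering by a dielectric body}
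\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The radiation pattern of a large transparent body is usually computed by tracing rays with the laws of Snell and Fresnel. We derive this method from Maxwell's equations. For every convex polyhedron, and for every convex body with analytic boundary, the polarized differential cross section converges weakly to the ray tracing pattern plus a forward diffraction peak, and the mean total cross section tends to twice the mean shadow area. The limit is taken through all real frequencies. We assume no absorption, no average over sizes and no absence of trapping. The result holds more generally for Lipschitz bodies whose rays satisfy three conditions that exclude interference. The main steps are a proof of Fresnel's laws for Wigner measures on a Lipschitz interface, and a proof that at every large wave number $k$ resonances affect only $o(k^2)$ incident fields.
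\end{abstract}

\section{Introduction}

A homogeneous lossless dielectric body in $\R^3$ is illuminated by time-harmonic plane waves of wave number $k$. Its far field is described by the scattering amplitude $F_k(\hat x,w)$, which maps the polarization of a wave arriving in direction $w$ to the field radiated in direction $\hat x$. Detectors measure quantities that are quadratic in $F_k$ and together form the Mueller matrix. We determine their limit as $k\to\infty$.

At a fixed frequency, $F_k$ can be obtained from boundary integral equations. Costabel and Le Lou\"er \cite{CL}, motivated by the design of dielectric lenses, extended the method of Kleinman and Martin \cite{KM} to single equations that are uniquely solvable on Lipschitz boundaries at all real frequencies. For bodies that are many wavelengths across, such equations become too expensive, and one traces rays instead. Each ray is split at the surface according to Fresnel's formulas, the energies of the emerging rays are added, and a forward peak is included that carries as much energy as the body intercepts. This is the classical theory of rainbows and halos \cite{vdH,MMR}. It is also the leading term in hybrid boundary element methods for penetrable polygons \cite{GHL}.

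The rigorous results known to us concern other situations. Majda \cite{Maj} and Melrose and Taylor \cite{MT} treat smooth convex impenetrable obstacles. Majda and Taylor \cite{MajT} find the first echo of a smooth transparent one. Fresnel's laws for Wigner measures at smooth interfaces are studied by Miller \cite{Mil} and, for Maxwell's system, by Taha \cite{Taha}. Jakobson, Safarov and Strohmaier \cite{JSS} analyze spectral averages for ray splitting at piecewise smooth interfaces, including the interference of different branches. We know of no earlier proof that ray tracing gives the limit of the full radiation pattern of a transparent body, for example a glass cube.

We prove this in Theorem~\ref{main}. There are three obstacles.

The first is the roughness of the surface. On a Lipschitz boundary the reflected ray is only a measurable function of the incident ray, and no parametrix is available. We treat all incident waves at once and bound their total energy in every ball of the size of a wavelength. Almost every boundary point can then be replaced by its tangent plane. Operator bounds on mixed states were used in a similar spirit for rough potentials by Figalli, Ligab\`o and Paul \cite{FLP}. Our bound rests on a multiplier of Morawetz type, as in \cite{PV} and \cite{CMS}.

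The second is trapping by total reflection. Already for the scalar problem with a smooth strictly convex body, resonances can approach the real axis faster than any power of $1/k$ \cite{PoV}. Polynomial bounds are recovered by deleting a set of frequencies \cite{LSW}. We keep every frequency and delete instead a space of incident fields of dimension $o(k^2)$. Since the scattering matrix is unitary, this space does not affect the limit. As in the theory of spectral clusters \cite{DG,SV}, we need the periodic rays to have measure zero.

The third is interference. Two rays arrive at each point of refraction, one from either side, and their energies do not determine what leaves. We label the energy by the incident line it comes from. For a fixed label, conservation of energy shows that only one of the two rays is lit.

Section~\ref{s2} describes the wave problem and the ray problem. Section~\ref{s3} contains the local estimates, and Section~\ref{s4} proves Fresnel's laws. Resonant fields are counted in Section~\ref{s5}, and the limit of the far field is found in Section~\ref{s6}.

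\section{The dielectric scattering problem}\label{s2}

Let $\Omega_i$ be a bounded Lipschitz domain with boundary $\Gamma$ and connected exterior $\Omega_e$. For $s\in\{i,e\}$, let $\nu_s$ be the unit normal pointing into $\Omega_s$. The permittivity $\epsilon$ and the permeability $\mu$ take positive constant values $\epsilon_s,\mu_s$ in $\Omega_s$, with $\epsilon_e=\mu_e=1$. We put $n_s=\sqrt{\epsilon_s\mu_s}$ and assume throughout that
\begin{equation}\label{mat}
(\epsilon_i-1)(\mu_i-1)\ge0,\qquad n_i\ne1 .
\end{equation}
This covers all nonmagnetic bodies.

\medskip\noindent\textbf{Notation:}
We write $h=1/k$, $B_R=B(0,R)$ and
$$u=(E,H),\qquad \D u=(i\curl H,-i\curl E),\qquad \m u=(\epsilon E,\mu H).$$
For $w\in S^2$, the plane of complex vectors orthogonal to $w$ is $w^\perp$. The space of square integrable tangential fields on $S^2$ is $\Xc$. The Herglotz operator
$$\Hc_\kappa f(x)=\kappa\int_{S^2}e^{i\kappa w\cdot x}f(w)\,dw$$
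is bounded from $\Xc$ to $L^2(B_R)$, uniformly in $\kappa\ge1$.

\medskip\noindent\textbf{The wave problem:}
Given $f\in\Xc$, find $u_f=(E_f,H_f)\in L^2_{\rm loc}(\R^3)$ such that
\begin{equation}\label{max}
\D u=k\m u
\end{equation}
in the sense of distributions and $E_f-\Hc_kf$ satisfies the Silver--M\"uller condition.

\medskip
This problem has a unique solution \cite{BHPS,CL}. At infinity,
$$(E_f-\Hc_kf)(x)\sim k\,\frac{e^{ik|x|}}{|x|}\int_{S^2}F_k(\hat x,w)f(w)\,dw,\qquad \hat x=x/|x| .$$
The scattering matrix $S=\Id+\frac{ik}{2\pi}F_k$ is unitary on $\Xc$, by Green's formula; see \cite{CK}. Let $P(w)$ and $Q(w)$ be Hermitian matrices on $w^\perp$ that depend continuously on $w$. They describe the illumination and the detector. The measured quantity is
\begin{equation}\label{Mk}
\mathcal M_k(P,Q)=\iint\tr\bigl(Q(\hat x)F_k(\hat x,w)P(w)F_k(\hat x,w)^*\bigr)\,d\hat x\,dw .
\end{equation}

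\medskip\noindent\textbf{The ray problem:}
Let $\Lc=\{l=(w,y):w\in S^2,\ y\in\R^3,\ y\cdot w=0\}$ be the space of oriented lines, with measure $dl=dy\,dw$. The lines meeting $\Gamma$ form a compact set $\Lc_\Gamma$. A \emph{ray} is a connected component of $l\setminus\Gamma$ with $l\in\Lc_\Gamma$. On the set $\Ec$ of rays we use the measure $de$ which equals $n_s^2\,dl$, counted with multiplicity, for rays in $\Omega_s$. Each $l\in\Lc_\Gamma$ contains one \emph{incoming} ray, which starts at infinity, and one \emph{outgoing} ray, which ends there. We call the sets of these rays $\Ec_-$ and $\Ec_+$, and identify each with $\Lc_\Gamma$.

A \emph{node} is a pair $(x,\eta)$, where $x\in\Gamma$, the vector $\eta$ is tangent at $x$, and $|\eta|<\max(1,n_i)$. Put $\xi_s=(n_s^2-|\eta|^2)^{1/2}$, with $\operatorname{Im}\xi_s\ge0$. If $|\eta|<n_s$, one ray of $\Omega_s$ \emph{arrives} at the node and one \emph{departs}. Their directions are given by $n_sw=\eta-\xi_s\nu_s$ and $n_sw=\eta+\xi_s\nu_s$. By the area formula,
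\begin{equation}\label{etendue}
de=n_s^2|w\cdot\nu_s|\,d\sigma\,dw=d\sigma\,d\eta .
\end{equation}
In particular $\Ec$ has finite measure. If two rays arrive at a node, each is the \emph{partner} $e^\sharp$ of the other.

A \emph{step} takes an arriving ray to a ray departing from the same node. The four kinds of steps, from $\Omega_s$ to $\Omega_{s'}$, are injective partial maps of $\Ec$, and they preserve measure by \eqref{etendue}. Almost every line meets $\Gamma$ finitely often, transversally, and only where $\Gamma$ has a tangent plane. We discard the other lines, the nodes with $|\eta|\in\{1,n_i\}$, and everything connected to these by forward and backward steps. This removes a null set.

Consider the problem with $k=1$ in which $\Gamma$ is replaced by its tangent plane at $x$. Its bounded solutions with tangential frequency $\eta$ have the form
\begin{equation}\label{plane}
E(y)=e^{i\eta\cdot y}\bigl(p_s^-e^{-i\xi_s\nu_s\cdot y}+p_s^+e^{i\xi_s\nu_s\cdot y}\bigr)
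\end{equation}
on each side with $|\eta|<n_s$, and they decay exponentially on a side with $|\eta|>n_s$. Fresnel's formulas say that the departing amplitudes $(\xi_s/\mu_s)^{1/2}p_s^+$ are obtained from the arriving amplitudes $(\xi_s/\mu_s)^{1/2}p_s^-$ by a \emph{unitary} matrix $\mathbf J(x,\eta)$. In the usual polarization bases, its reflection and transmission coefficients are
$$\frac{\zeta_s-\zeta_{s'}}{\zeta_s+\zeta_{s'}},\qquad\frac{2\sqrt{\zeta_s\zeta_{s'}}}{\zeta_s+\zeta_{s'}},\qquad\text{with }\zeta_s=\xi_s/\mu_s\text{ or }\zeta_s=\xi_s/\epsilon_s .$$
The block of $\mathbf J$ belonging to a step is its Jones matrix $J$.

A \emph{path} $\gamma=(e_0,\dots,e_N)$ is a sequence of $N\ge0$ steps. We write $J_\gamma$ for the product of their Jones matrices and call $e_\gamma=e_N$ a \emph{descendant} of $e_0$. The ray $e_0$ is \emph{periodic} if $e_N=e_0$ for some path with $N\ge1$. A path is \emph{clean} if none of $e_0^\sharp,\dots,e_{N-1}^\sharp$ is a descendant of $e_0$. Distinct clean paths from the same incoming ray end at distinct rays, as one sees by following them backwards.

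Let $\mathcal P(l)$ be the set of paths from the incoming ray of $l$ to $\Ec_+$. For such a path, $l_\gamma$ and $w_\gamma$ denote the line and the direction of $e_\gamma$. The ray tracing pattern is
\begin{equation}\label{R}
\mathcal R(P,Q)=\int_{\Lc_\Gamma}\sum_{\gamma\in\mathcal P(l)}\tr\bigl(Q(w_\gamma)J_\gamma P(w)J_\gamma^*\bigr)\,dl .
\end{equation}

\begin{lemma}\label{escape}
For almost every $l\in\Lc_\Gamma$ we have $\sum_{\gamma\in\mathcal P(l)}J_\gamma^*J_\gamma=\Id$ on $w^\perp$.
\end{lemma}
\begin{proof}
By unitarity at the nodes, it suffices to show that $\sum\tr J_\gamma^*J_\gamma$, taken over the paths with $N$ steps from the incoming ray of $l$, tends to zero as $N\to\infty$. Using unitarity backwards from any ray $e$, we find $\sum J_\gamma J_\gamma^*\le\Id$, where the sum is over all paths from $\Ec_-$ to $e$. Since steps preserve measure, the first expression, summed over $N$ and integrated over $l$, is at most $2|\Ec|<\infty$.
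\end{proof}

We shall use the following conditions.
\begin{itemize}
\item[(R1)] Almost no ray is periodic.
\item[(R2)] For almost every incoming ray, all paths starting from it are clean.
\item[(R3)] For almost every $l\in\Lc_\Gamma$, we have $l_\gamma\ne l$ for all $\gamma\in\mathcal P(l)$.
\end{itemize}

\begin{lemma}\label{examples}
Every Lipschitz polyhedron satisfies {\rm(R1)}. Every convex polyhedron, and every convex body with real analytic boundary, satisfies {\rm(R1)--(R3)}.
\end{lemma}
\begin{proof}
For a polyhedron, fix a cyclic sequence of faces and media. The vertices of a closed path form a critical point of the optical length $\sum n_{s_j}|x_{j+1}-x_j|$ on the product of the face planes. This function is convex, so all critical points are minimizers. Between two minimizers each term must be affine, and therefore their segments have the same directions. Thus periodic rays have only countably many directions.

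Let $\Omega_i$ be convex. Follow the interior billiard from $x_0\in\Gamma$ in direction $d$, let $x_N$ be its $N$th boundary point, and put $v=x_N-x_0$. If $\Gamma$ is analytic, then $v$ is analytic on the connected set of transversal pairs $(x_0,d)$. Moreover $\Gamma$ contains no segment. Hence, as $d$ tends to a tangent direction, the first $N$ chords shrink and their directions tend to the same limit. So $v\ne0$ near tangency, and $v/|v|$ tends to that tangent direction. It follows that $v$ vanishes only on a null set, which is the classical proof of (R1); compare \cite{SV}.

For a convex body, a path from an incoming ray can fail to be clean only if the interior billiard returns to its first node. Thus (R1) implies (R2).

Suppose that (R3) fails. Then for some $N$ and a set of $(x_0,d)$ of positive measure, $v$ is nonzero and parallel to the incident direction $w$. Denote parts tangential at $x_0$ by the subscript $T$. Snell's law $w_T=n_id_T$ gives
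\begin{equation}\label{ret}
n_i^2\,(v\cdot\nu_i)^2|d_T|^2=|v_T|^2\bigl(|d|^2-n_i^2|d_T|^2\bigr).
\end{equation}
In the analytic case this holds identically. Dividing by $|v|^2$ and letting $d$ become tangent, we get $n_i=1$, a contradiction.

For a polyhedron, fix $x_0$ and the sequence of faces so that \eqref{ret} holds for a set of directions of positive measure. Unfolding shows that $v$ is a multiple of $Ld$ for a linear map $L$. Then \eqref{ret} with $v=Ld$ is a polynomial identity in $d$. Its left side is a product of complex linear forms, while the last factor on the right is irreducible because $n_i\ne1$. Hence $Ld\cdot\nu_i=0$ identically, which contradicts the transversality of $w$.
\end{proof}

\section{Local estimates and Wigner measures}\label{s3}

Condition \eqref{mat} gives an estimate that is uniform in the frequency, whatever the trapping.

\begin{lemma}\label{mor}
Let $\overline{\Omega_i}\subset B_R$, and let $u$ solve \eqref{max} in $B_{R+3}$. For $|x_0|\le R$ and $0<r\le1$,
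$$\int_{B(x_0,r)}|u|^2\le Cr\int_{B_{R+3}}|u|^2,$$
where $C$ is independent of $k$, $x_0$, $r$ and $u$.
\end{lemma}
\begin{proof}
Let $X_0=(x-x_0)/\max(r,|x-x_0|)$. Choose $\chi\in C_c^\infty(B_{R+2})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{R+1}$. Since $\Gamma$ is Lipschitz, there is a vector field $X_1\in C_c^\infty(B_{R+2})$ with $X_1\cdot\nu_e\ge2$ almost everywhere on $\Gamma$. Put $X=\chi X_0\pm X_1$, where $\pm$ is the common sign of $1-\epsilon_i$ and $1-\mu_i$. Then $\pm X\cdot\nu_e\ge1$. If $\m_\delta$ is a mollification of $\m$, it follows that $X\cdot\nabla\m_\delta\ge0$ for small $\delta$.

Let $v$ be $u$ multiplied by a cutoff in $C_c^\infty(B_{R+3})$ that equals $1$ on $B_{R+2}$. As $\D$ is self-adjoint, we can solve $(\D-i\m_\delta)v_\delta=(\D-i\m)v$ in $L^2(\R^3)$. We have $v_\delta\to v$ in $L^2$, because
$$(\D-i\m_\delta)(v_\delta-v)=i(\m_\delta-\m)v .$$
In $B_{R+2}$, both parts of $\m_\delta v_\delta$ are divergence free, so $v_\delta\in H^1_{\rm loc}$ there. Also
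$$\D v_\delta-k\m_\delta v_\delta=(k-i)(\m u-\m_\delta v_\delta)\to0\quad\text{in }L^2(B_{R+2}).$$
For smooth $\epsilon$ and $\Div(\epsilon E)=0$, we have
$$\Div\bigl(\epsilon\operatorname{Re}E\otimes\bar E-\tfrac12\epsilon|E|^2\Id\bigr)=\epsilon\operatorname{Re}(\curl E\times\bar E)-\tfrac12|E|^2\nabla\epsilon .$$
Apply this to both parts of $v_\delta$ and add. The curl terms cancel, up to an error that tends to zero in $L^1$. Integrating against $X$ and letting $\delta\to0$, we obtain
$$\int\epsilon\,q_X(E)+\mu\,q_X(H)\le0,\qquad q_X(E)=\tfrac12|E|^2\Div X-\operatorname{Re}\bigl(\bar E\cdot(E\cdot\nabla)X\bigr).$$
Now $q_{X_0}(E)$ equals $|E|^2/(2r)$ in $B(x_0,r)$ and $|X_0\cdot E|^2/|x-x_0|\ge0$ outside this ball. Since $|q_X(E)-\chi q_{X_0}(E)|\le C|E|^2$, the lemma follows.
\end{proof}

\begin{definition}
A \emph{family} is a sequence of linear maps $U=U_k$, with $k\to\infty$, from Hilbert spaces to solutions of \eqref{max} in $\R^3$, which for every $R$ are bounded into $L^2(B_R)$ uniformly in $k$. We write $u_j=(E_j,H_j)$ for the images of an orthonormal basis, and $U^E$ for the electric part of $U$.
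\end{definition}
The sums over $j$ below do not depend on the basis. We pass to subsequences without comment. A sequence of operators is called bounded if its norms are bounded uniformly in $k$.

\begin{lemma}\label{ldos}
For every family, locally uniformly in $x\in\R^3$,
$$h^2\sum_j\int_{|y|<1}|u_j(x+hy)|^2\,dy\le C .$$
\end{lemma}
\begin{proof}
The rescaled fields solve $\D u=\m u$ in $B_3$, with coefficients between fixed positive bounds. By Lemma~\ref{mor}, the rescaled map $U$ has norm at most $C/h$ into $L^2(B_3)$. It therefore suffices to show that the restriction of such solutions from $B_3$ to $B_1$ has bounded Hilbert--Schmidt norm.

Let $\chi$ be a cutoff supported in the ball where the equation holds. Regard $V=\chi E$ as a field on a torus, and write $V=\nabla\phi+V'$ with $\Div V'=0$. Then $\|V'\|\le C(\|\curl V\|_{H^{-1}}+\|V\|_{H^{-1}})$. Pairing $\epsilon V$ with $\nabla\phi+V'$ gives
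$$\|V\|\le C\bigl(\|\Div\epsilon V\|_{H^{-1}}+\|\curl V\|_{H^{-1}}+\|V\|_{H^{-1}}\bigr).$$
By the equation, the three functions on the right are bounded pointwise multiples of $u$. The same holds for $\chi H$. The embedding $L^2\to H^{-1}$ belongs to the Schatten class of exponent $4$. Hence so do the restrictions from $B_3$ to $B_2$ and from $B_2$ to $B_1$, with uniform bounds. Their product is Hilbert--Schmidt.
\end{proof}

Define
$$\Cc_h(x,z)=h^2\sum_jE_j(x+hz/2)\,E_j(x-hz/2)^* .$$
Where $\operatorname{dist}(x,\Gamma)>(1+|z|)h$, this matrix and its $z$-derivatives are locally uniformly bounded, by Lemma~\ref{ldos} and interior estimates. Since $E_j$ solves the Helmholtz equation there, we have the exact identity
\begin{equation}\label{transport}
\nabla_x\cdot\nabla_z\,\Cc_h=0 .
\end{equation}

\begin{lemma}\label{wig}
Along a subsequence, $\Cc_h$ converges in $\Omega_s$, weakly in $x$ and together with its $z$-derivatives, to
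$$\Cc(x,z)=n_s\mu_s\int_{S^2}e^{in_sw\cdot z}\,W(x,w)\,dw .$$
The \emph{density} $W(x,w)$ is a nonnegative matrix on $w^\perp$. It is locally bounded on $\R^3\times S^2$, and it is constant along almost every ray and almost every line missing $\Gamma$.
\end{lemma}
\begin{proof}
The limit is the Fourier transform of the Wigner measure of the family; see \cite{GMMP}. This measure is nonnegative. It is carried by $|\xi|=n_s$ by the Helmholtz equation, transversal because $\Div E_j=0$, and invariant along lines by \eqref{transport}. We must show that it has a bounded density.

Let $B(x_0,2r)\subset\Omega_s$ with $r\le\frac12$. Let $\chi$ be a cutoff at scale $r$ in this ball, equal to $1$ on $B(x_0,r)$. For large $k$, Caccioppoli's inequality and Lemma~\ref{mor} show that $[\Delta,\chi]U^E$ has norm at most $Ckr^{-1/2}$. Writing $|D|=\sqrt{-\Delta}$, we deduce
\begin{equation}\label{shell}
\chi U^E=(|D|-n_sk+i/r)^{-1}Z,\qquad\|Z\|\le Cr^{-1/2}.
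\end{equation}
For $\chi_1\in C_c^\infty(B(x_0,r))$ and $\beta\in C_c^\infty(\R^3\setminus0)$, we compute the Hilbert--Schmidt norm of $\chi_1\beta(hD)(|D|-n_sk+i/r)^{-1}$ and obtain
$$\limsup h^2\sum_j\|\chi_1\beta(hD)\chi E_j\|^2\le C\|\chi_1\|^2\int_{S^2}|\beta(n_sw)|^2\,dw .$$
The constant is independent of $r$ and locally uniform in $x_0$.
\end{proof}

Thus $W$ defines a bounded function on $\Ec$. The construction also applies to free fields, and to pairs of families, for which it gives a nonnegative block matrix. In particular, two families whose difference has zero density have the same density. For $0\le\chi\in C_c^\infty(\Omega_s)$ we also get
\begin{equation}\label{cs}
\limsup h^2\Bigl|\sum_j\int\chi\,E^1_j\cdot\overline{E^2_j}\Bigr|\le C\iint\chi\sqrt{\tr W^1\tr W^2}\,dx\,dw .
\end{equation}

We next recall the semiclassical calculus on $\Xc$ \cite{Zw}. Identify $\Lc$ with $T^*S^2$, so that $e^{-ikw\cdot y}$ is concentrated on the lines through $y$. A \emph{symbol} $a(l)$ is a smooth, compactly supported field of endomorphisms of $w^\perp$. We choose a quantization $\Op$ that takes nonnegative scalar symbols to nonnegative operators, and put
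$$\tau(T)=(2\pi h)^2\Tr T,\qquad\hs T^2=\tau(TT^*).$$
Then $\tau(\Op a)\to\int\tr a\,dl$ and $\|\Op a\|\le\sup|a|+o(1)$. Products and adjoints correspond to those of the symbols, with remainders that are $O(h)$ in operator norm and in the trace norm given by $\tau$. A bounded sequence $X$ of operators into $\Xc$ has, along a subsequence, a bounded density $\omega[X]\ge0$ defined by
$$\tau(\Op(a)XX^*)\to\int\tr(a\,\omega[X])\,dl .$$

For $\chi\in C_c^\infty(\R^3)$, the operator $\Hc_k^*\chi\Hc_k$ has kernel $k^2\hat\chi(k(w-w'))$. Up to a remainder as above, it follows that
\begin{equation}\label{herg}
\Hc_k^*\chi\Hc_k=(2\pi)^2\Op\Bigl(\int_l\chi\Bigr).
\end{equation}
Since also $\beta(hD)\Hc_k=\Hc_k\beta(w)$, the free fields $\Hc_kX$ have density $\omega[X]$ on each line.

\begin{lemma}\label{ends}
Let $X$ be bounded, and assume that $f\mapsto u_{Xf}$ is a family, with density $W$.
\begin{itemize}
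\item[(i)] $W=\omega[X]$ on $\Ec_-$ and on the lines missing $\Gamma$, and $W=\omega[SX]$ on $\Ec_+$.
\item[(ii)] $\hs{(S-\Id)X}$ is bounded. If $c$ is a scalar symbol equal to $1$ near $\Lc_\Gamma$, then $\hs{(\Id-\Op c)(S-\Id)X}\to0$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\theta$ be smooth, zero near $\overline{\Omega_i}$, and equal to $1$ outside a small neighborhood of $\overline{\Omega_i}$. Put $E^{sc}=E_f-\Hc_kf$, $g=-[\Delta,\theta]E^{sc}$ and $\Phi(x)=e^{ik|x|}/(4\pi|x|)$. Then
\begin{equation}\label{rep}
\begin{gathered}
\theta E^{sc}=\Phi*g,\qquad(S-\Id)f=\frac{i}{8\pi^2k}\Hc_k^*g,\\
\theta E^{sc}-\Hc_k(S-\Id)f=\bar\Phi*g .
\end{gathered}
\end{equation}
On the family, $g/k$ is bounded in $L^2$ by Caccioppoli's inequality, and it has fixed compact support. So (ii) follows from \eqref{herg}.

By nonstationary phase, the kernel $\Phi(x-y)$ with $y\in\supp\nabla\theta$ is $O(h^\infty)$ microlocally at any $(x,w)$ whose backward half-line misses $\supp\nabla\theta$. Hence $E_f-\Hc_kf$ has zero density far upstream on every line. Using $\bar\Phi$, we see likewise that $E_f-\Hc_kSf$ has zero density far downstream. This proves (i).
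\end{proof}

\section{Fresnel's laws on a Lipschitz interface}\label{s4}

\begin{theorem}\label{fresnel}
Let $W$ be the density of a family. At almost every node there is a matrix $\mathbf W\ge0$ whose diagonal blocks are the values of $W$ on the arriving rays, such that the diagonal blocks of $\mathbf J\mathbf W\mathbf J^*$ are the values of $W$ on the departing rays.
\end{theorem}
\begin{proof}
\emph{Step 1: blow-up.} For $x\in\Gamma$ and compactly supported $\phi,\psi\in L^2(\R^3)^6$, put
$$q_h(x;\phi,\psi)=h^2\sum_j\langle u_j(x+h\,\cdot),\phi\rangle\,\overline{\langle u_j(x+h\,\cdot),\psi\rangle}.$$
Let $\|\phi\|_*$ be the sum of the $L^2$ norms of $\phi$ on the cubes of a unit grid. Lemma~\ref{ldos} gives $|q_h|\le C\|\phi\|_*\|\psi\|_*$ for small $h$. Along a subsequence, $q_h$ converges weak-$*$ in $L^\infty(\Gamma)$. For almost every $x$, the limit is a nonnegative form $q(x;\cdot,\cdot)$ with the same bound.

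The convergence persists if $\phi$ and $\psi$ depend on $x$ and $h$, have uniformly bounded supports and norms, and converge in $L^2$ for almost every $x$. To see this, approximate their limits by step functions of $x$ and use the uniform bound.

At almost every $x$, the coefficient $\m(x+h\,\cdot)$ converges in $L^2_{\rm loc}$ to the coefficient $\m_x$ of the tangent half-spaces. Therefore
\begin{equation}\label{flat}
q(x;(\D-\m_x)\phi,\psi)=0\qquad\text{for }\phi\in C_c^\infty .
\end{equation}
In a graph chart, translate the horizontal coordinate of $x$ by $ht'$, where $t'\in\R^2$. This does not change the weak-$*$ limit, since translations are strongly continuous on $L^1$. On the other hand, it has the same effect as translating $\phi$ and $\psi$ by a vector that converges, by Rademacher's theorem, to the tangent vector above $t'$. Hence $q(x;\cdot,\cdot)$ is invariant under tangential translations, for almost every $x$.

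\emph{Step 2: the flat problem.} Fix such an $x$. The form $q$ is the Gram form of a distribution $\mathbf u$ with values in a Hilbert space. Tangential translations act on this space by a strongly continuous unitary group. On each bounded spectral subspace of this group, \eqref{flat} is a linear ordinary differential equation in the normal variable for the four tangential components of $\mathbf u$. Its coefficients are bounded and piecewise constant.

Solving this equation and using the spectral theorem, we write $q=\int q_\eta\,M(d\eta)$. Here $M$ is a positive measure, and $q_\eta$ is a sum of squares of at most four solutions of the flat problem with tangential frequency $\eta$. The bound on $q$ is uniform under translations. By Fatou's lemma, for $M$-almost every $\eta$ these solutions contain no term that grows exponentially or linearly. On side $s$ they are therefore of the form \eqref{plane} if $|\eta|<n_s$, independent of the normal variable if $|\eta|=n_s$, and decaying if $|\eta|>n_s$.

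Let $M_s^\pm(d\eta)$ be the covariance measures of the amplitudes $p_s^\pm$ on $|\eta|<n_s$. They are finite, by Fatou's lemma applied to averages in the normal variable. Let $\Cc^x(y,z)$ be the covariance of the electric field at the points $y\pm z/2$, both on side $s$. Decaying terms, constant terms and the products of $p_s^+$ with $p_s^-$ contribute expressions that do not depend on $\nu_s\cdot z$. Consequently
\begin{equation}\label{J}
\nu_s\cdot\nabla_z\Cc^x(y,z)=i\sum_\pm\pm\int e^{i(\eta\pm\xi_s\nu_s)\cdot z}\,\xi_s\,M_s^\pm(d\eta)=:\mathcal J_s(x,z),
\end{equation}
independently of $y$.

\emph{Step 3: matching.} Fix $z$ and $L>|z|+1$. Let $\theta_h$ be the indicator of $\{x\in\Omega_s:\operatorname{dist}(x,\Gamma)>(L+1)h\}$, mollified at radius $h$. For $a\in C_c^\infty(\R^3)$, identity \eqref{transport} gives
$$\int\theta_h\nabla a\cdot\nabla_z\Cc_h\,dx+\int a\,\nabla\theta_h\cdot\nabla_z\Cc_h\,dx=0 .$$
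The first integral tends to $\int_{\Omega_s}\nabla a\cdot\nabla_z\Cc\,dx$.

In the second we use graph charts and write the integration variable as $x+ht\mathbf e$, where $x\in\Gamma$, $\mathbf e$ is the vertical direction and $t$ is bounded. For almost every $x$, the function $\theta_h(x+hy)$ converges in $C^1_{\rm loc}$ to a function of $\nu_s\cdot y$ that rises from $0$ to $1$. By the mean value property for the Helmholtz equation, the entries of $\nabla_z\Cc_h(x+ht\mathbf e,z)$ are, on the support of $\nabla\theta_h$, combinations of values $q_h(x;\phi,\psi)$ with test functions depending only on $t$ and $z$. Step~1 and \eqref{J} show that the second integral tends to $\int_\Gamma a\,\mathcal J_s\,d\sigma$.

Since $W$ is bounded and constant on rays, integration along lines gives
$$\int_{\Omega_s}(w\cdot\nabla a)\,W\,dx=-\int_\Gamma a\,(w\cdot\nu_s)\,W\,d\sigma$$
for almost every $w$. We conclude that, for almost every $x\in\Gamma$,
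$$\mathcal J_s(x,z)=i\,n_s^2\mu_s\int_{S^2}(w\cdot\nu_s)\,e^{in_sw\cdot z}\,W(x,w)\,dw .$$
Compare this with \eqref{J}, using \eqref{etendue} and the uniqueness of the Fourier transform. We obtain $(\xi_s/\mu_s)M_s^\pm(d\eta)=W(e_s^\pm)\,d\eta$, where $e_s^-$ and $e_s^+$ are the arriving and departing rays. Now take for $\mathbf W$ the density, with respect to $d\eta$, of the joint covariance of the arriving amplitudes $(\xi_s/\mu_s)^{1/2}p_s^-$.
\end{proof}

We do not know the off-diagonal block of $\mathbf W$. The next definition records what remains when it is eliminated. Matrices are measured in the trace norm.

\begin{definition}
A \emph{flux} is a finite measure $\lambda$ on $\Ec$, whose values are nonnegative matrices, such that $\rho=\tr\lambda$ has the following properties.
\begin{itemize}
\item[(K)] For every Borel set of nodes, the arriving rays and the departing rays have the same $\rho$-measure.
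\item[(F)] For each kind of step $\mathsf t$ and every $t>0$, we have on the domain of $\mathsf t$
$$|\mathsf t^*\lambda-J\lambda J^*|\le t\rho+(1+t^{-1})\,\sharp^*\rho .$$
Here $\mathsf t^*$ and $\sharp^*$ denote pullback of measures, and $\sharp^*\rho=0$ on rays without a partner.
\end{itemize}
\end{definition}
The off-diagonal block of $\mathbf W$ has norm at most $(\tr W(e)\tr W(e^\sharp))^{1/2}$. So Theorem~\ref{fresnel} shows that $W\,de$ is a flux. We shall split it into fluxes that have atoms, to which the following lemma applies.

\begin{lemma}\label{tree}
Let $\lambda$ be a flux.
\begin{itemize}
\item[(i)] If $e_0$ is not periodic, then $\rho(\{e_0\})\le\rho(\Ec_-)$.
\item[(ii)] Let $e_0\in\Ec_-$ and $P\ge0$, and let $\vartheta$ be the total variation of $\lambda|_{\Ec_-}-P\delta_{e_0}$. For every clean path $\gamma$ with $N$ steps from $e_0$,
$$|\lambda(\{e_\gamma\})-J_\gamma PJ_\gamma^*|\le C(\vartheta+\sqrt\vartheta),$$
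where $C$ depends only on $N$ and an upper bound for $\tr P$.
\end{itemize}
\end{lemma}
\begin{proof}
Property (K) for the set of all nodes gives $\rho(\Ec_+)=\rho(\Ec_-)$. We may thus assume that $e_0\notin\Ec_+$. Let $V$ be the countable set of nodes at which descendants of $e_0$ arrive. Since $e_0$ is not periodic, the rays departing from $V$ form the set $A$ of descendants other than $e_0$. The rays arriving at $V$ are $e_0$, the elements of $A\setminus\Ec_+$, and a set $A'$ of rays that are not descendants. By (K),
$$\rho(\{e_0\})+\rho(A')=\rho(A\cap\Ec_+)\le\rho(\Ec_-).$$
This proves (i).

In case (ii) it gives $\rho(A')\le\vartheta$. All partners along a clean path belong to $A'$. Let $d_j$ be the error after $j$ steps. Then $d_0\le\vartheta$, and (F) with the optimal $t$ yields
$$d_{j+1}\le d_j+2\sqrt{(\tr P+d_j)\vartheta}+\vartheta .$$
The estimate follows by induction.
\end{proof}

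\begin{lemma}\label{label}
Let $U$ be a family, and let $Y$ be a bounded sequence of operators from its parameter spaces to $\Xc$. For scalar symbols $b\ge0$, put $T_b=Y^*\Op(b)Y$. Along a subsequence, all the families $UT_b^{1/2}$ have densities $W_b$, and there are fluxes $\lambda_l$, measurable in $l\in\Lc$, such that
$$W_b\,de=\int_\Lc b(l)\,\lambda_l\,dl .$$
\end{lemma}
\begin{proof}
The correlation $\Cc_h$ of $UT_b^{1/2}$ is linear in $b$, and it is bounded by $C\sup b$ in the limit. A diagonal argument gives a common subsequence. The map $b\mapsto W_b\in L^\infty(\Ec)$ is positive, linear and bounded. By Riesz's theorem it defines a finite measure on $\Lc\times\Ec$.

Let $\ell(e)>0$ be the length of the part of $e$ in a fixed ball containing $\overline{\Omega_i}$. Then
$$\int\ell(e)\tr W_b\,de\le C\limsup h^2\Tr T_b\le C\int b\,dl .$$
So the marginal on $\Lc$ is absolutely continuous, and disintegration defines $\lambda_l$.

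Properties (K) and (F) amount to countably many linear equations and inequalities: test them with a countable generating algebra of sets, a countable dense set of matrices, and rational $t$. They hold for $W_b\,de$ for all $b\ge0$. Hence they hold for $\lambda_l$ for almost every $l$.
\end{proof}

\section{Resonant fields}\label{s5}

A bounded sequence $G$ of operators on $\Xc$ defines, along a subsequence, a positive measure $\Theta_G$ on $\Lc\times\Lc$ by
$$\tau\bigl(\Op(a)\,G\Op(b)\,G^*\bigr)\to\int b(l)\,a(l')\,d\Theta_G(l,l')$$
for scalar symbols $a,b$.

\begin{lemma}\label{diag}
For every symbol $c$,
$$\limsup|\tau(\Op(c)G)|\le C\|c\|_{L^2}\;\Theta_G\bigl(\{(l,l):l\in\supp c\}\bigr)^{1/2}.$$
\end{lemma}
\begin{proof}
Choose finitely many real scalar symbols $\beta_j$, with supports of diameter at most $r$ that meet $\supp c$, such that $\sum\beta_j^2\le1$ with equality on $\supp c$. Choose cutoffs $\tilde\beta_j$ equal to $1$ on $\supp\beta_j$, whose supports overlap a bounded number of times. Then
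$$\tau(\Op(c)G)=\sum_j\tau\bigl(\Op(\tilde\beta_jc)\,\Op(\beta_j)G\Op(\beta_j)\bigr)+o(1).$$
Apply the Cauchy--Schwarz inequality. The sum of the $\hs{\Op(\tilde\beta_jc)}^2$ is at most $C\|c\|_{L^2}^2+o(1)$. The sum of the $\hs{\Op(\beta_j)G\Op(\beta_j)}^2$ tends to $\int\sum\beta_j(l)^2\beta_j(l')^2\,d\Theta_G$. Finally let $r\to0$.
\end{proof}

\begin{theorem}\label{few}
Assume {\rm(R1)}, and let $B$ be a ball containing $\overline{\Omega_i}$. For every $\delta>0$ there is a constant $C_\delta$ with the following property. For all sufficiently large $k$ there is an orthogonal projection $\Pi$ in $\Xc$ such that
$$\operatorname{rank}(\Id-\Pi)\le\delta k^2,\qquad\|u_{\Pi f}\|_{L^2(B)}\le C_\delta\|f\|\quad\text{for all }f\in\Xc .$$
The maps $f\mapsto u_{\Pi f}$ form a family.
\end{theorem}
\begin{proof}
Convolution with $\Phi$ has norm $O(1/k)$ between $L^2$ spaces on bounded sets. So \eqref{rep} gives
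\begin{equation}\label{allballs}
\|u_f\|_{L^2(B_R)}\le C_R\bigl(\|u_f\|_{L^2(B)}+\|f\|\bigr).
\end{equation}
Thus the last assertion follows from the first.

Suppose that the first assertion fails. By the spectral theorem, there are a sequence $k\to\infty$ and finite-dimensional subspaces of $\Xc$, of dimension at least $\delta k^2$, on which $\|f\|\le o(1)\|u_f\|_{L^2(B)}$. Give these spaces the norm $\|u_f\|_{L^2(B)}$. By \eqref{allballs}, the maps $U:f\mapsto u_f$ form a family. By Lemma~\ref{ends}, for every bounded $Z$ the density of $UZ$ vanishes on $\Ec_-$ and on the lines missing $\Gamma$.

On the other hand, $h^2\sum\|u_j\|_{L^2(B)}^2\ge\delta$. By Lemma~\ref{ldos}, thin neighborhoods of $\Gamma$ and $\partial B$ contribute little to this sum. Elsewhere $H_j$ is a multiple of $h\curl E_j$. Hence the density of $U$ is nonzero in some ball $B'$ with closure in $\Omega_s$, for $s=i$ or $s=e$. Choose $0\le\chi\in C_c^\infty(B')$ so that the density does not vanish almost everywhere on $\{\chi>0\}$.

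By Plancherel's formula, $\int_0^\infty\|\Hc_\kappa^*v\|^2\,d\kappa$ is a constant times the squared norm of the divergence free part of $v$. The Wigner measure is transversal, so
$$\liminf\int_0^\infty h^2\sum_j\|\Hc_\kappa^*\chi E_j\|^2\,d\kappa>0 .$$
As in \eqref{shell}, and by Lemma~\ref{ldos}, the quantity $h^2\sum\|(|D|-n_sk)\chi E_j\|^2$ is bounded. So the range $|\kappa-n_sk|>K$ contributes only $O(K^{-2})$ to the integral. We can therefore choose $\kappa=n_sk+O(1)$ such that the bounded operators
$$Y=\Hc_\kappa^*\chi U^E$$
satisfy $\liminf\hs Y>0$.

For the rest of the proof we use the calculus on $\Xc$ with parameter $1/\kappa$. Put $G=YY^*$. If $c=1$ near the lines meeting $\overline{B'}$, then \eqref{herg} gives $\tau(\Op(c)G)=\hs Y^2+o(1)$. By Lemma~\ref{diag},
\begin{equation}\label{pos}
\Theta_G(\{l=l'\})>0 .
\end{equation}

Apply Lemma~\ref{label} to $U$ and $Y$, and note that $G\Op(b)G^*=YT_bY^*$. For a scalar symbol $a\ge0$ and $Z=T_b^{1/2}$, we have
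$$\Tr\bigl(\Op(a)YZZ^*Y^*\bigr)=\Tr\bigl((U^EZ)^*\,\chi\,\Hc_\kappa\Op(a)YZ\bigr).$$
The free fields $\Hc_\kappa\Op(a)YZ$ have density proportional to $a^2\omega[YZ]$. For a line $l\in\Lc_\Gamma$ meeting $B'$, let $e(l)$ be the ray containing $l\cap B'$. Set $\varphi_b(l)=\tr W_b(e(l))$ for these lines, and $\varphi_b(l)=0$ for all others. By \eqref{cs},
$$\int a\tr\omega[YZ]\,dl\le C\int a\sqrt{\varphi_b\tr\omega[YZ]}\,dl .$$
As $a$ is arbitrary, $\tr\omega[YZ]\le C\varphi_b$ almost everywhere, with $C$ independent of $b$. This is an inequality between measures on $\Lc\times\Lc$. On the diagonal it gives
$$\Theta_G(\{l=l'\})\le C\int\tr\lambda_l(\{e(l)\})\,dl,$$
where the integral is over the lines for which $e(l)$ is defined.

But $\lambda_l(\Ec_-)=0$ for almost every $l$, and by (R1) almost no $e(l)$ is periodic. By Lemma~\ref{tree}(i), the integral is zero. This contradicts \eqref{pos}.
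\end{proof}

\section{The limit of the far field}\label{s6}

We first describe how the scattering matrix moves energy between lines.

\begin{theorem}\label{egorov}
Assume {\rm(R1)}. Let $a\ge0$ and $p$ be symbols, and put $b=pp^*$. Then
\begin{multline}\label{lower}
\liminf_{k\to\infty}\tau\bigl(\Op(a)S\Op(b)S^*\bigr)\ge\int_{\Lc\setminus\Lc_\Gamma}\tr(ab)\,dl\\
+\int_{\Lc_\Gamma}\sum_{\gamma\in\mathcal P(l)\ \rm clean}\tr\bigl(a(l_\gamma)J_\gamma b(l)J_\gamma^*\bigr)\,dl .
\end{multline}
If {\rm(R2)} also holds, then for all symbols $a,b$ the limit exists and equals the right side.
\end{theorem}
\begin{proof}
Let $\Pi$ be given by Theorem~\ref{few}. Since $S$ is unitary,
$$\hs{(S-\Id)(\Id-\Pi)}\le4\pi\sqrt\delta .$$
Apply Lemma~\ref{ends}(ii) with $X=\Pi$. It shows that $\hs{S-\Id}$ is bounded. Letting $\delta\to0$, it also gives $\hs{(\Id-\Op c)(S-\Id)}\to0$ for real $c$ equal to $1$ near $\Lc_\Gamma$. The identity $S^*-\Id=-S^*(S-\Id)$ gives the same conclusion with the factors reversed. Thus
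\begin{equation}\label{loc}
\hs{S-\Id}\le C,\qquad\hs{(S-\Id)-\Op(c)(S-\Id)\Op(c)}\to0 .
\end{equation}
Fix a subsequence along which $\omega=\omega[S\Op p]$ exists. By \eqref{loc}, $\omega=b$ outside $\Lc_\Gamma$.

Now fix $\delta\le1$, and apply Lemma~\ref{label} to $Uf=u_{\Pi f}$ and $Y=\Op(p)^*$. We write $\beta$ for the scalar symbol, so that $T_\beta=\Op(p)\Op(\beta)\Op(p)^*$. By Lemma~\ref{ends},
$$W_\beta=\omega[\Pi T_\beta^{1/2}]\ \text{ on }\Ec_-,\qquad W_\beta=\omega[S\Pi T_\beta^{1/2}]\ \text{ on }\Ec_+ .$$
Without the projection we would have $\omega[T_\beta^{1/2}]=\beta b$. To estimate the difference, take finitely many $\beta_j\ge0$ with $\sum\beta_j\le1$, and symbols $a_j$ of norm at most $1$. Then
\begin{multline}\label{proj}
\Bigl|\sum_j\tau\bigl(\Op(a_j)(\Pi T_{\beta_j}\Pi-T_{\beta_j})\bigr)\Bigr|\\
\le(2+o(1))\sum_j\hs{(\Id-\Pi)T_{\beta_j}^{1/2}}\,\hs{T_{\beta_j}^{1/2}}\le C\sqrt\delta+o(1),
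\end{multline}
by the Cauchy--Schwarz inequality. Here $C$ depends only on $p$.

The functions $\sum\beta_j(l)a_j(l')$ are dense in the unit ball of the continuous matrix functions vanishing at infinity. Therefore \eqref{proj} bounds a total variation. If $\vartheta(l)$ denotes the total variation of $\lambda_l|_{\Ec_-}-b(l)\delta_l$, we obtain
$$\int_{\Lc_\Gamma}\vartheta(l)\,dl\le C\sqrt\delta .$$

Choose $0\le\beta\le1$ equal to $1$ near $\supp p$. Clean paths end at distinct rays, so Lemma~\ref{tree}(ii) gives, for every $N$,
$$\int_{\Ec_+}\tr(aW_\beta)\,de\ge\int_{\Lc_\Gamma}\sum_\gamma\tr\bigl(a(l_\gamma)J_\gamma b(l)J_\gamma^*\bigr)\,dl-C_N\delta^{1/4}.$$
The sum is over the clean paths in $\mathcal P(l)$ with at most $N$ steps, and $C_N$ is independent of $\delta$. The argument for \eqref{proj} also shows that $W_\beta$ and $\omega$ differ on $\Ec_+$ by at most $C\sqrt\delta$ in $L^1$. Letting first $\delta\to0$ and then $N\to\infty$, we obtain \eqref{lower}.

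In other words, $\omega\,dl$ dominates the matrix-valued measure defined by the right side of \eqref{lower}. Under (R2), the trace of that measure has total mass $\int\tr b\,dl$, by Lemma~\ref{escape}. By unitarity,
$$\int\tr\omega\,dl\le\lim\hs{S\Op p}^2=\int\tr b\,dl .$$
So the two measures coincide. The limit does not depend on the subsequence, and it extends to all symbols by linearity.
\end{proof}

We can now state the main result. Let $\alpha(w)$ be the area of the shadow of $\Omega_i$ in direction $w$, and recall the definitions \eqref{Mk} and \eqref{R}.

\begin{theorem}\label{main}
Assume that
\begin{itemize}
\item[(i)] $\epsilon_i$ and $\mu_i$ are positive and satisfy \eqref{mat},
\item[(ii)] $\Omega_i$ is a convex polyhedron, a convex body with real analytic boundary, or any bounded Lipschitz domain with connected exterior that satisfies {\rm(R1)--(R3)}.
\end{itemize}
Then for all continuous Hermitian $P$ and $Q$,
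\begin{equation}\label{limit}
\lim_{k\to\infty}\mathcal M_k(P,Q)=\mathcal R(P,Q)+\int_{S^2}\alpha(w)\tr\bigl(Q(w)P(w)\bigr)\,dw .
\end{equation}
In particular, the total cross section, averaged over incident directions and polarizations, satisfies
$$\lim_{k\to\infty}\frac1{8\pi}\iint\tr(F_kF_k^*)\,d\hat x\,dw=\frac{2}{4\pi}\int_{S^2}\alpha(w)\,dw .$$
For a convex body the right side equals $|\Gamma|/2$. If $P$ and $Q$ have disjoint supports, \eqref{limit} holds without {\rm(R3)}.
\end{theorem}
\begin{proof}
By Lemma~\ref{examples}, the two classes of convex bodies satisfy (R1)--(R3). We have
$$\mathcal M_k(P,Q)=\tau\bigl(Q(S-\Id)P(S-\Id)^*\bigr).$$
By the first bound in \eqref{loc}, we may assume that $P$ and $Q$ are smooth. Let $0\le c\le1$ be a scalar symbol equal to $1$ near $\Lc_\Gamma$, and put $a=c^2Q$ and $b=c^2P$. By \eqref{loc},
$$\mathcal M_k(P,Q)=\tau\bigl(\Op(a)S\Op(b)S^*\bigr)+\tau(\Op(ab))-2\operatorname{Re}\tau\bigl(\Op(ba)S\bigr)+o(1).$$
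Since $\Lc_\Gamma$ is compact, we can make $r=|\supp c\setminus\Lc_\Gamma|$ as small as we like. By Theorem~\ref{egorov}, the first term tends to $\mathcal R(P,Q)+O(r)$. The second tends to $\int\alpha\tr(QP)\,dw+O(r)$.

The third term vanishes if the supports of $P$ and $Q$ are disjoint. In general, Theorem~\ref{egorov} determines $\Theta_S$. Under (R3), this measure gives mass $2r$ to the diagonal over $\supp c$. By Lemma~\ref{diag}, the third term is $O(\sqrt r)$ in the limit. Letting $r\to0$ proves \eqref{limit}.

The formula for the total cross section follows by taking $P=Q=\Id$ and using Lemma~\ref{escape}. Its value for convex bodies is Cauchy's formula for the mean shadow area.
\end{proof}

\section{Discussion}

The integral equations of \cite{CL} remove the spurious resonances from the dielectric scattering problem. Theorem~\ref{few} limits the effect of the genuine ones. If periodic rays have measure zero, as they do for every polyhedron, the solution operator is bounded at every large frequency outside an arbitrarily small fraction of the roughly $k^2$ incident fields that reach the body. Theorem~\ref{main} then identifies the radiation pattern with the one computed by ray tracing, with all orders of internal reflection and with polarization.

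The convergence in \eqref{limit} is weak. It requires an integration over incident and observed directions, although the ranges may be arbitrarily small. It gives no rate, and it does not describe the wave structure of a rainbow or of the forward peak. Nor does it bound the field excited by one particular plane wave.

We have verified (R2) and (R3) only for the two classes of convex bodies in Lemma~\ref{examples}. They express that the intensities of different waves may be added. For nonconvex polyhedra, Theorem~\ref{few} and the lower bound \eqref{lower} hold with no further geometric hypothesis. Parallel faces, however, can bring different branches together, and one should then expect interference terms like those in \cite{JSS}. For impenetrable bodies, interference of the kind excluded by (R3) is studied in \cite{LSV}. We have not determined the limit in the presence of such interference, and we have not shown that (R2) is generic among nonconvex bodies.

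\end{document}
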